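\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bs}{\mathbf s}
\newcommand{\bL}{\mathbf L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\W}{\mathbb W}

\begin{document}

\title[Sharp decay of conical averages]{Sharp decay of conical averages of Fourier transforms of measures in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the optimal decay rate for conical $L^2$ averages of Fourier transforms of $k$-dimensional measures in $\R^{n+1}$ is $k-2+\frac{n+1}{k}$, for every integer $k$ between $3(n+1)/4$ and $n-1$. The optimal rate is also found on an explicit interval to the right of each of these integers, and to within $O(1/n)$ for all dimensions above $(n+1)/2$. Sharp fractal maximal inequalities for the wave equation follow.

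The proof turns a wave into a random incidence between a point and a plank. At most pairs of scales this incidence has a local product structure, which forces translation invariance.
\end{abstract}
\maketitle

\section{Introduction}

For $n\ge4$ and $0<\alpha\le n$, let $\beta(\alpha,\Gamma^n)$ be the supremum of the numbers $\beta$ for which
\[ \int_{1/2\le|\xi|\le1}|\widehat\mu(R\xi,R|\xi|)|^2\,d\xi\le C_\beta\,\mu(\R^{n+1})\,c_\alpha(\mu)\,R^{-\beta} \]
holds for all $R\ge1$ and all finite Borel measures $\mu$ on the unit ball of $\R^{n+1}$. Here $c_\alpha(\mu)=\sup_{x,r}r^{-\alpha}\mu(B(x,r))$. Let $s_n^{\max}(\alpha)$ be the infimum of the $s$ for which
\[ \int\sup_{0<t<1}\big|e^{it\sqrt{-\Delta}}f\big|\,d\mu\le C_s\big(\mu(\R^n)c_\alpha(\mu)\big)^{1/2}\|f\|_{H^s} \]
holds for all such measures in $\R^n$. Harris \cite[Theorem~3.1]{H26} showed that these are the same problem: $s_n^{\max}(\alpha)=\frac12(n-\beta(\alpha,\Gamma^n))$.

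For $\frac{n+1}2<\alpha<n$ and $k=\lfloor\alpha\rfloor$, the best known upper bound is
\begin{equation}\label{upper}
\beta(\alpha,\Gamma^n)\le\min\left\{\frac{\alpha+n-2}{2},\ \alpha-1+\frac{n+1-\alpha}{k},\ \alpha-\frac{2\alpha-n-1}{k+1}\right\}.
\end{equation}
The first term is from the Knapp example \cite{CHL}. The others are due to Du, Harris and Li \cite[Proposition~2.4]{DHL}, who used lattice examples related to those of \cite{Du,LR}. The main result here is a lower bound of almost the same form.

\begin{theorem}\label{main}
Let $n\ge4$ and $0<\alpha\le n$. For every integer $k$ with $2\le k\le n$,
\[ \beta(\alpha,\Gamma^n)\ge\min\left\{\alpha,\ \frac{\alpha+n-2}{2},\ \alpha-1+\frac{n+1-\alpha}{k},\ \alpha-\frac{2\alpha-n+1}{k+3}\right\}. \]
\end{theorem}

The third term is at most the fourth exactly when $(k-3)(\alpha-k)\le 4k-3(n+1)$. Comparison with \eqref{upper} therefore gives the following.

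\begin{corollary}\label{sharp}
Let $k$ be an integer with $\frac34(n+1)\le k\le n-1$. If
\[ k\le\alpha\le k+\frac{4k-3(n+1)}{k-3}, \]
then
\[ \beta(\alpha,\Gamma^n)=n-2s_n^{\max}(\alpha)=\min\left\{\frac{\alpha+n-2}{2},\ \alpha-1+\frac{n+1-\alpha}{k}\right\}. \]
In particular, $\beta(k,\Gamma^n)=k-2+\frac{n+1}{k}$.
\end{corollary}

\begin{remark}
These intervals have total length asymptotic to $(1-3\ln\frac43)n\approx0.137n$. The theorem does not determine $\beta$ for every $\alpha$, but for all $\frac{n+1}2<\alpha<n$ it is within $2/(\lfloor\alpha\rfloor+3)$ of \eqref{upper}. If $\beta_0$ denotes the lower bound in Theorem~\ref{main}, then by \cite[Proposition~2.1]{DHL} the divergence set of a wave with $H^s$ data has Hausdorff dimension at most $\alpha$ whenever $s>\frac12(n-\beta_0)$.
\end{remark}

The decay rate was determined by Erdo\u{g}an \cite{Er} for $n=2$ and by Cho, Ham and Lee \cite{CHL} for $n=3$. For $n\ge4$ and $\frac{n+1}2<\alpha<n$, the best previous lower bounds are those of \cite{DHL}, which improve \cite{H19} and are sharp when $n=4$ and $\alpha\ge19/5$. For large $n$ they have the form $\alpha-\alpha/n+O(1/n)$, whereas Theorem~\ref{main} gives $\alpha-2+n/\alpha+O(1/n)$. The sharp rates in those works all come from Knapp type examples. Corollary~\ref{sharp} shows that the lattice examples are optimal in a range where the Knapp prediction is false. The first such case is $\beta(6,\Gamma^7)=16/3$.

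The proof starts with parabolic rescaling and narrow decoupling, as in the work of Du and Zhang \cite{DZ}. The induction is not stopped at the first broad scale. Its whole history is recorded as a random pair consisting of a point $x$ and a direction $\theta$. Since conditional entropy is monotone, at most pairs of scales the local distribution of $x$ is nearly a product measure, simultaneously for several $\theta$. Such a measure must be translation invariant. This is in the spirit of the high entropy method of Einsiedler and Katok \cite{EK}, and of \cite{Ho,LY}. A closely related phenomenon appears in the work on spread-out Furstenberg sets \cite{CSWZ,OS}. The scales at which invariance occurs form sumsets, which are estimated by a variant of Mann's theorem \cite{Ma}. Its proof was suggested by the decomposition of branching functions used by Ren and Wang \cite{RW}.

The flat direction of the cone is the main obstacle to a sharp exponent, because the points may concentrate in the thin direction of the planks. It is shown that the thickened planks then form a new configuration of the same kind, much as in the high-low method \cite{GSW}. Passing to an extremal configuration removes the loss.

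\section{Reduction to a random plank}

Put $m=n-1$ and $d=n+1$. For $x=(z,y,t)\in\R\times\R^m\times\R$ and $\theta\in\R^m$, let
\[ x_\theta=\big(z+\theta\cdot y+\tfrac12|\theta|^2t,\ y+\theta t,\ t\big), \]
so that $(x_\theta)_{\theta'}=x_{\theta+\theta'}$. Let
\[ u(x)=\int_1^2\int_{[0,1)^m}e^{2\pi i\omega(z+\theta\cdot y+|\theta|^2t/2)}f(\omega,\theta)\,d\theta\,d\omega,\qquad \|f\|_2=1. \]
For a union $X$ of lattice unit cubes in $[0,R)^d$, let $C_X=\sup_{x,\,r\ge1}r^{-\alpha}|X\cap B(x,r)|$. After a finite partition of the cone and a linear change of variables, the reduction in \cite[Section~2]{DHL} shows that it is enough to prove $\int_X|u|^2\lesssim C_XR^{\gamma_0}$ for every
\begin{equation}\label{gamma0}
\gamma_0>\max\left\{0,\ \frac{\alpha-m+1}{2},\ \frac{\alpha-d+k}{k},\ \frac{2\alpha-m}{k+3}\right\}.
\end{equation}
Suppose that this fails for some $\gamma_0$. Take a sequence of counterexamples with $R=K^{2M}$, where $K$ is a power of $2$, and take further parameters with
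\[ 1\ll\rho^{-1}\ll\delta^{-1}\ll r\ll K\ll M . \]
Each term tends to infinity as fast as needed in terms of those to its left. The symbol $\log$ means $\log_K$. The symbol $\eta$ denotes quantities tending to zero as $K\to\infty$, which are therefore negligible compared with $\rho$, $\delta$ and $1/r$. Write $A\lessapprox B$ for $A\le K^\eta B$.

A \emph{cap of level $j$} is a dyadic cube of side $K^{-j}$, and $\theta_j$ is the corner of the one containing $\theta$. For $\bs=(s_1,s_2,s_3)\in\mathbb Z^3$, partition the pairs $(x,\theta)$ according to $\theta_j$ and the dyadic box containing $x_{\theta_j}$ with sides $K^{s_1}$ in $z$, $K^{s_2}$ in $y$ and $K^{s_3}$ in $t$. The parts are the \emph{cells of level $j$ and shape $\bs$}. The shape is \emph{$j$-admissible} if $s_2-s_1\le j$ and $s_3-s_2\le j$. In that case, changing $\theta_j$ by $O(K^{-j})$ distorts the boxes by a bounded factor. Put
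\[ \bL(s,j)=(s,\ s+j,\ s+2j). \]
The \emph{planks of level $j$} are the level $j$ cells of shape $\bL(0,j)$.

The following is the narrow refined decoupling theorem \cite[Theorem~3.1]{DHL}, in the present coordinates.

\begin{theorem}\label{dec}
Let $1\le J\le m$ and $p=2(J+2)/J$. Let $\W$ be a set of level $1$ planks whose directions are within $O(1/K)$ of an affine $J$-plane. Suppose that each $F_T$, $T\in\W$, is bounded by $1$, decays rapidly away from $T$, and has Fourier support in the dual box tangent to the cone. Let $\cY$ be a union of unit cubes in a cube of side $K^2$, each meeting at most $\nu$ of the dilates $K^\varepsilon T$. If $\varepsilon=\varepsilon(K)\to0$ slowly enough, then
\[ \int_{\cY}\Big|\sum_{T\in\W}F_T\Big|^p\lessapprox\nu^{p/2-1}|\W|K^{m+2}. \]
\end{theorem}

The transversality hypothesis of \cite{DHL} holds because the orthogonal complement of the subspace determined by the $J$-plane is uniformly spacelike. By dyadic pigeonholing, the theorem holds with $|\W|K^{m+2}$ replaced by the sum of the $p$th powers of the $L^p$ norms of the $F_T$, weighted by a large power of the rescaled distance to $T$. Gaussian averaging then extends it to functions with values in a Hilbert space.

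For a random pair $(x,\theta)$, let $\ell_j(\bs)$ be the logarithm of the probability of the cell containing the sample. Probabilities of random variables are always evaluated at the sample. Say that a random variable $\cQ$ \emph{splits time at scale $l$} if, given its value, two non-adjacent dyadic intervals of length $K^{l-2}$ each contain $t$ with probability at least $K^{-C_0}$. Here $C_0$ is a large dimensional constant.

\begin{proposition}\label{chain}
There is a random pair $(x,\theta)$, with $x$ the centre of a cube of $X$, and there are random variables $\cQ_j,J_j,a_j,v_j$ for $0\le j<M$, with the following properties.
\begin{enumerate}[(i)]
\item $\cQ_j$ determines $\theta_j$ and $J_j\in\{0,\dots,m\}$. It determines $x$ up to a bounded dilate of a box of shape $(\log M+3,j+3,2j+2)$. Given $\cQ_j$, there are $J_j+1$ caps of level $j+1$, each containing $\theta$ with probability at least $K^{-C_0}$, such that any points chosen one from each of their closures are affinely independent.
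\item $-C\le a_j\le1+\eta$, and $a_j\le\eta$ unless $\cQ_j$ splits time at scale $2j+2$. Also
\[ v_j\ge 2a_j+m-J_j\min\{1,1-a_j\}-\eta. \]
\item For any $i<j$, with probability $1-\eta$,
\begin{align*}
2\sum_{l<M}a_l&\ge\log(C_XR^{\gamma_0})-\eta M,\\
\ell_j(\bL(0,j))-\ell_j(\bL(0,i))&\ge\sum_{i\le l<j}v_l-\eta M.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
At the cost of a factor $C^M\le R^\eta$, assume that each of the first $M$ base $K$ digits of each coordinate of $\theta$ has a fixed residue modulo $4$ on the support of $f$. The part $u_\tau$ of $u$ from a cap $\tau$ is then obtained from that of the parent cap by a smooth multiplier. Let $\varphi_\tau$ be the probability density proportional to $(1+|\cdot|)^{-10d}$, in coordinates where the planks of $\tau$ are unit cubes. Let $\Phi_\tau$ be the convolution of these densities over $\tau$ and all its ancestors. For a plank $T$ of $\tau$ with centre $c_T$, put
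\[ h(T)^2=|u_\tau|^2*\Phi_\tau(c_T). \]
By local constancy and Plancherel's theorem,
\begin{equation}\label{energy}
\sum_{q\subset X}h(q)^2\gtrsim C_XR^{\gamma_0-\eta},\qquad \sum_Th(T)^2K^{mM}\lesssim1,
\end{equation}
where the second sum is over the level $M$ planks in $0\le t<R$.

\emph{One step.} Fix $\tau$, and rescale so that its planks are unit cubes $q$. Fix a dyadic cube $Q$ of side $K^2$, and a set $\cY$ of unit cubes in $Q$ with $h(q)\sim h$. The function $F(x)=u_\tau(x-\cdot)\in L^2(\Phi_\tau)$ has norm $\sim h(q)$ on $q$. Multiply it by a band-limited time cutoff which is at least $1$ on $Q$, and decompose it into wave packets $F_T$. These are indexed by the planks $T$ of the children of $\tau$ with the same time interval as $Q$. Local constancy gives $\|F_T\|\lesssim h(T)$, with rapid decay away from $T$. Since the densities vary slowly, $h(T)\le K^Ch$ near $Q$, and $h(T)$ grows at most polynomially with the distance from $Q$.

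Call $q$ and $T$ \emph{adjacent} if $q$ meets $K^\varepsilon T$. On $q$, the planks which are not adjacent to $q$, and those with $h(T)<K^{-C}h$, contribute negligibly. Pigeonholing the size $h'$ of $h(T)$ gives a family $\W$ and a set $\cY'\subset\cY$ with
\begin{equation}\label{group}
|\cY'|\gtrapprox|\cY|,\qquad \Big\|\sum_{T\in\W}F_T\Big\|_{L^2(q)}\gtrapprox h\quad(q\in\cY').
\end{equation}
Sort $\W$ dyadically by the number $\deg T$ of adjacent cubes of $\cY'$. Pigeonhole one class, and a subset of $\cY'$ each of whose cubes has $\sim\nu$ adjacent planks in that class, so that \eqref{group} persists with logarithmic losses. Discard planks of degree zero. Repeat until a round reduces the number of adjacent pairs by a factor less than $K^\varepsilon$. This takes $O(1/\varepsilon)$ rounds, and afterwards
\[ 1\le\deg T\lessapprox\bar D:=\nu|\cY'|/|\W|\qquad(T\in\W). \]
Call $\cY'$ a \emph{group}. Repeating the procedure on the remaining cubes partitions $\cY$ into $\lessapprox1$ groups.

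Choose directions of $\W$ one at a time, each as far as possible from the affine span of the previous ones, for as long as this distance exceeds $C/K$. Let $J+1$ be the number chosen. For large $C$, their caps have the independence property in (i). All directions of $\W$ lie within $C/K$ of a $J$-plane, so $\nu\lessapprox K^J$. Put $\mathcal A=|\cY'|h^2/(|\W|h'^2K^m)$, and let $n_t$ be the number of unit time intervals meeting $\cY'$. Then
\begin{equation}\label{three}
\mathcal A\lessapprox\min\Big\{\bar DK^{J-m},\ (\bar DK^{J-m})^{2/(J+2)},\ n_t\Big\}.
\end{equation}
The first bound follows from $h\lessapprox\nu h'$. The second follows from Theorem~\ref{dec}, and equals the first if $J=0$. The third follows from orthogonality at each fixed time.

\emph{The chain.} A state $S_j$ consists of a level $j$ plank $T_j$ and labels $g_0,\dots,g_{j-1}$. Choose $T_0=q\subset X$ with probability proportional to $h(q)^2$, and let $x$ be its centre. Given the law of $S_j$, consider the states with the same labels and cap whose planks lie in the same rescaled cube $Q$. Sort them dyadically by $h$ and by conditional probability, and divide each class into groups. The label $g_j$ records the class, the group, and the position of $Q$ modulo a large constant. The $i$th probability class has conditional probability $\lesssim K^{2d}2^{-i}$, so $g_j$ has entropy at most $\eta$.

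Let $\cQ_j$ consist of the cap, $Q$ and $g_0,\dots,g_j$, and let $J_j$ be the number $J$ of the group. Choose $T_{j+1}$ uniformly among the planks of $\W$ adjacent to $T_j$. Then $S_{j+1}$ determines $\cQ_j$. Let $\theta$ be the corner of the last cap. The time intervals of the $T_j$ are nested. Adding the displacements shows that $x$ is within $O(MK^\varepsilon)$ of $T_j$ in the first coordinate and within $O(K^{j+\varepsilon})$ in the second. This gives (i).

Put $\mathcal E_j=h(T_j)^2K^{mj}$, and define
\[ K^{2a_j}=\frac{\PP(S_{j+1})\,\mathcal E_j}{\PP(S_j)\,\mathcal E_{j+1}},\qquad K^{-v_j}=\PP(S_j\mid S_{j+1}). \]
Then $K^{v_j}\sim\deg T_{j+1}$ and $K^{2a_j}\sim\mathcal A\deg T_{j+1}/\bar D$. Thus (ii) follows from \eqref{three}. The sum of the $a_j$ telescopes, and the labels have total entropy at most $\eta M$, so \eqref{energy} gives the first part of (iii).

By the Markov property, $\sum_{i\le l<j}v_l=-\log\PP(S_i,\dots,S_{j-1}\mid S_j)$. The state $S_j$ and the level $j$ cell of shape $\bL(0,j)$ determine each other up to conditional entropy $\eta M$. The same is true of $(S_i,\dots,S_j)$ and the level $j$ cell of shape $\bL(0,i)$. Markov's inequality gives the second part of (iii).
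\end{proof}

\section{Local product structure}

For finite random variables,
\[ \EE\frac{\PP(\mathcal V\mid\mathcal U)}{\PP(\mathcal V\mid\mathcal U,\mathcal U')}\le1. \]
If $\mathcal V$ takes at most $N$ values on each atom of $\mathcal U$, then $\EE[1/\PP(\mathcal V\mid\mathcal U)]\le N$. Similarly, the $L$-fold dilate of the cell of the sample has on average $O(L^d)$ times its probability. Let $E$ denote nonnegative random errors with $\PP(E>\lambda)\lesssim K^{-c\lambda}$, so that $\EE E\le\eta$. With $(d_1,d_2,d_3)=(1,m,1)$, these facts give
\begin{equation}\label{lip}
0\le\ell_j(\bs)-\ell_j(\bs-e_i)\le d_i+E.
\end{equation}
If $\bs\le\bs'$ are $j$-admissible and $j'\ge j$, then $|\ell_{j'}(\bs)-\ell_j(\bs)|\le m(j'-j)+E$ and
\begin{equation}\label{level}
\ell_{j'}(\bs')-\ell_{j'}(\bs)\le\ell_j(\bs')-\ell_j(\bs)+E.
\end{equation}
If $\bs\le\bs'$ and $s_i=s_i'$, then
\begin{equation}\label{super}
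\ell_j(\bs)-\ell_j(\bs-e_i)\le\ell_j(\bs')-\ell_j(\bs'-e_i)+E.
\end{equation}

Fix $(s,j)$ with $s,j\ge0$ and $s+2j\le2M$. Let $(x',\theta')$ be an independent copy of $(x,\theta)$. Take the law of $(x'-x)_\theta$ on the event $\theta'_j=\theta_j$. Rescale it so that boxes of shape $\bL(s,j)$ become unit cubes, and normalise it to give mass $1$ to $[-1,1]^d$. Call the result $\mu$. Define $\mu^+$ in the same way using the event $\theta'_{j+1}=\theta_{j+1}$. A \emph{product measure} means one of the form $\mu_z\otimes\mu_y\otimes\mu_t$.

\begin{lemma}\label{product}
Fix $K$ and $W$, and let $M\to\infty$. For all but a proportion $o(1)$ of the pairs $(s,j)$, with probability at least $1-1/W$, some product measure is within bounded Lipschitz distance $1/W$ of both $\mu$ and $\mu^+$ on $[-W,W]^d$.
\end{lemma}

\begin{proof}
In this proof, translate the dyadic grids by a uniformly random vector, and condition all entropies on it. Fix $\Lambda$ large in terms of $K$ and $W$, and fix $\Lambda'$ much larger. All averages are over $(s,j)$.

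For fixed $j$ and bounded $l$, the entropy of $\theta_{j+l}$ given the level $j$ cell is bounded, and it increases with the shape. It therefore telescopes in $s$. Hence, for any two nested shapes within a bounded distance of $\bL(s,j)$,
\begin{equation}\label{indep}
I(\theta_{j+l}\,;\ \text{finer cell}\mid\text{coarser cell})\quad\text{has average }O(1/M).
\end{equation}

Put $j'=j+\Lambda'$, and consider shapes $\bs$ within $2\Lambda$ of $\bL(s,j)$. Given $\theta_{j'+1}$, the boxes in the coordinates $x_{\theta_{j'}}$ and $x_{\theta_{j'+1}}$ differ by a shear of relative size $\kappa=K^{O(\Lambda)-\Lambda'}$. The two partitions have the same entropy up to $O(\kappa)$. Indeed, for fixed $x$, the box containing $x$ is uniformly placed. Each box therefore lies in the $(1+O(\kappa))$-fold enlargement of a box distributed like the other. By Jensen's inequality, this enlargement increases the expected logarithm of the probability by $O(\kappa)$.

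Let $H_i(\bs,j')$ be the entropy of the level $j'$ cell of shape $\bs-e_i$, given that of shape $\bs$. It is bounded, and it increases with the other two coordinates of $\bs$. By the previous paragraph and \eqref{indep} at level $j'$, the average of $|H_i(\bs,j'+1)-H_i(\bs,j')|$ is $O(\kappa+1/M)$. Now telescope $H_3$ along the lines $s+2j=\text{const}$, and $H_1$ along the lines $s=\text{const}$, keeping $\bs-\bL(s,j)$ fixed. It follows that the nonnegative quantities
\begin{gather*}
H_3(\bs,j')-H_3(\bs-2e_1-e_2,j'),\\
H_1(\bs+e_2+2e_3,j')-H_1(\bs,j')
\end{gather*}
have average $O(\kappa+1/M)$. As the offset $\bs-\bL(s,j)$ varies, these dominate the conditional mutual informations between single digits of any two of the three coordinates.

By the chain rule, given the level $j'$ cell of shape $\bL(s+\Lambda,j)$, the three coordinates at resolution $\bL(s-\Lambda,j)$ have total correlation of average $O_\Lambda(\kappa+1/M)$. By Pinsker's inequality they are nearly independent. By \eqref{indep}, conditioning on $\theta_{j'}$ instead of $\theta_j$ or $\theta_{j+1}$ hardly changes the normalised local law. With high probability the coarse cell contains $[-W,W]^d$ and has mass bounded independently of $\Lambda'$. Since $\Lambda'$ is arbitrary, the lemma follows.
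\end{proof}

Put $\eta_0=(\ln K)^{-1/2}$ and $\bL=\bL(s+10,j)$. Say that the $z$-digit $s$ is \emph{saturated at level $j$} if
\[ \ell_{j+1}(\bL)-\ell_{j+1}(\bL-e_1)\ge1-\eta_0. \]
Say that the $y$-digit $s+j$ is \emph{$i$-saturated at level $j$} if
\[ \ell_{j+1}(\bL)-\ell_{j+1}(\bL-e_2)\ge i-\eta_0. \]
Put
\[ \Delta(s,j)=\ell_j(\bL(s,j))-\ell_j(\bL(s,j-1)). \]
A \emph{witness for $(s,j)$} is a random variable each of whose atoms lies in a bounded dilate of a level $j$ cell of shape $\bL(s,j)$. For example, the level $j'$ cell of shape $\bL(s',j')$ is a witness if $j'\ge j$ and $s'+2j'=s+2j$. So is $\cQ_i$ if $2i+2=s+2j$ and $s\ge\log M+10$.

\begin{proposition}\label{rigid}
For all but a proportion $\eta$ of the pairs $(s,j)$, and for any witness $\cQ$, the following hold with probability $1-\eta$.
\begin{enumerate}[(a)]
\item Suppose that $J_j\ge1$ and that $\cQ$ splits time at scale $s+2j$. Then at level $j$ the $z$-digits within $5$ of $s$ are saturated, and the $y$-digits within $5$ of $s+j$ are $J_j$-saturated.
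\item If $J_j\ge1$, then either the $z$-digit $s$ is saturated at level $j$, or $\Delta(s,j)\le m-J_j+\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $K$, and take $W$ large in terms of $K$. Call a sample \emph{good} if the conclusion of Lemma~\ref{product} holds and $\mu([-L,L]^d)\le K^{2C_0}L^{d+1}$ for all $L\ge1$. For most $(s,j)$, a sample fails to be good with probability $O(K^{-2C_0})$. So, with probability $1-\eta$, the sample is good, and each of the $J_j+1$ caps in Proposition~\ref{chain}(i) contains the direction of a good sample with the same $\cQ_j$. For $s\ge\log M+10$, the measures $\mu$ of these samples differ from that of the given sample only by a bounded translation, a bounded normalising factor and a change of coordinates $x\mapsto x_\zeta$.

When $\cQ$ splits time, it selects a pair of time intervals. There are $O(K^4)$ possible pairs on each level $j$ cell of shape $\bL(s,j)$. With probability $1-\eta$, the pair of the sample therefore has conditional probability at least $K^{-5}$ in its cell. Adding over the atoms of $\cQ$ which select that pair shows that $\mu$ gives mass at least $K^{-C}$ to each of the two intervals, inside a bounded box.

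By compactness as $W\to\infty$, it remains to study a nonzero measure $\mu=\mu^+=\mu_z\otimes\mu_y\otimes\mu_t$ of polynomial growth. Its image under $x\mapsto x_\zeta$ is a product for each of $J+1$ bounded, affinely independent vectors $\zeta$, where $J=J_j$.

A translate of a nonzero measure of polynomial growth which is proportional to that measure must equal it. Now disintegrate the image of $\mu$ over $(y,t)$. The translates of $\mu_z$ by $\zeta\cdot y+\frac12|\zeta|^2t$ are proportional to each other for almost all $(y,t)$, and are therefore equal. By continuity this holds on the whole support. The image of $\mu_y\otimes\mu_t$ under $(y,t)\mapsto(y+\zeta t,t)$ is then a product, and the same argument applies to it. Thus, for $y,y'\in\operatorname{supp}\mu_y$ and $t,t'\in\operatorname{supp}\mu_t$,
\begin{align*}
\mu_z&\text{ has the periods }\zeta\cdot(y-y')\text{ and }\tfrac12|\zeta|^2(t-t'),\\
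\mu_y&\text{ has the period }\zeta(t-t').
\end{align*}

In case (a), there are $t\ne t'$ in a bounded interval. So $\mu_z$ has a bounded nonzero period, and $\mu_y$ has $J$ bounded independent periods. Enlarging a box of side at least $K$ by the factor $K$ then multiplies its mass by $\gtrsim K$ for $\mu_z$, and by $\gtrsim K^J$ for $\mu_y$. Replacing centred boxes by cells costs an error $E$. This proves (a).

For (b), the same argument applies if $\mu_z$ has a bounded nonzero period. Otherwise, in a bounded box, $\mu$ is supported at a single time, with $y$ in an affine plane of dimension at most $m-J$. Before passing to the limit, all but a negligible part of the cell of shape $\bL(s,j)$ is then covered by $O(K^{m-J})$ cells of shape $\bL(s,j-1)$. This gives $\Delta(s,j)\le m-J+\eta$, outside an event of probability $\eta$.
\end{proof}

\section{Counting along staircases}

The \emph{grid} consists of the multiples of $\rho M$. The \emph{sampled levels} are the grid levels together with $r$ independent, uniformly random levels. The \emph{diagonal $s$} is the set of pairs $(s,j)$. Let $A_s$ be the union of the intervals $(s+2j-2,s+2j]$ for which the level $j$ cell of shape $\bL(s,j)$ splits time at scale $s+2j$. For $s=0$ use instead the intervals $(2j,2j+2]$ for which $\cQ_j$ splits time at scale $2j+2$. If a cell does not split time, its last two time digits carry information at most $\eta$, outside an event of probability $\eta$.

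By Markov's inequality and the order of the parameters, the sample and the sampled levels can be fixed so that the following hold.
\begin{enumerate}[(1)]
\item Proposition~\ref{chain}(iii) holds for consecutive sampled levels. Every error in \eqref{lip}--\eqref{super} is $O(\log M)$. For all $s$,
\[ \ell_0(s,s,s)-\ell_0(0,0,0)\le\log C_X+\alpha s+O(\log M). \]
\item The errors in the proof of Lemma~\ref{stair} below sum to $o(M)$. The number of staircases to be considered there depends only on $\rho$ and $r$.
\item Apart from $\delta M$ digits, a digit which is saturated (or $i$-saturated) at $\delta M$ levels of a grid interval is so at a sampled level of that interval.
\item All but $o(M)$ diagonals $s>0$ are \emph{regular}. This means that (3) applies to the $z$-digit $s$, that the errors along the diagonal sum to $o(M)$, that Proposition~\ref{rigid}(b) holds at all but $o(M)$ of its levels, and that Proposition~\ref{rigid}(a) holds for all but $\delta M^2$ pairs consisting of a time in $A_s$ and a lower level. The last property also holds for $A_0$.
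\item Any grid interval containing $\delta M$ levels with $J_j\ge1$ contains such a level which is sampled, and at which Proposition~\ref{rigid}(a) holds for all but $o(M)$ values of $s$, with the cell itself as witness.
\end{enumerate}

Let $V(s;j_1,j_2)$ be the sum of $\ell_{j'}(\bL(s,j'))-\ell_{j'}(\bL(s,j))$ over consecutive sampled levels $j<j'$ in $[j_1,j_2]$. For $s\le s'$, apply \eqref{level} to the shapes $\bL(s,j)\le\bL(s',j)$ and telescope. This gives
\begin{equation}\label{compare}
V(s;j_1,j_2)\le V(s';j_1,j_2)+O(s'-s)+o(M).
\end{equation}
For regular $s$, \eqref{level} also gives
\begin{equation}\label{micro}
V(s;j_1,j_2)\le\sum_{j_1<j\le j_2}\Delta(s,j)+o(M).
\end{equation}

All limits are taken along a fixed free ultrafilter on the sequence of counterexamples. A \emph{triangle} is a choice, for each member of the sequence, of a diagonal $s_*$ and levels $j_1<j_2$ with $\lim(j_2-j_1)/M>0$. The diagonal $s_*$, called the \emph{edge}, must be either $0$ or regular.

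Within a triangle, subtract $\bL(s_*,j_1)$ from shapes and $j_1$ from levels. Then divide all scales, $\ell$ and $V$ by $2(j_2-j_1)$. This preserves admissibility. Levels $b$ now range over $[0,1/2]$ and times over $[0,1]$. Sets of digits or levels are regarded as unions of intervals. Write $A$ for the normalised $A_{s_*}$, $J(b)$ for $J_j$, and $V(s,b)=V(s;0,b)$. Put
\begin{gather*}
N(s)=\ell_0(s,s,s)-\ell_0(0,0,0),\\
G(\sigma,b)=V(0,b)+\ell_b(\sigma-b,\sigma,\sigma+b)-\ell_b(0,b,2b)\qquad(b\le\sigma\le1-b).
\end{gather*}
In the limit these functions are Lipschitz, with constants depending only on $n$.

\begin{lemma}\label{stair}
In any triangle, let $b_1\le\sigma_1\le1-b_1$ and $t_1=\sigma_1+b_1$. Let $\Sigma$ be a nondecreasing staircase in the $(s,\sigma)$-plane, with corners on the grid, from $(\sigma_1-b_1,\sigma_1)$ to $(s_0,\sigma_0)$. Suppose that $0\le\sigma-s\le t_1-\sigma+O(\rho)$ on $\Sigma$, and put $b^*=\sigma_0-s_0$.

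Let $Z$ be the measure of the set of $z$-digits $s$ which are crossed by $\Sigma$ at a point $(s,\sigma)$ and are saturated at a sampled level in $[0,\sigma-s]$. For a $y$-digit $\sigma$ crossed at $(s,\sigma)$, let $P(\sigma)$ be the largest $i$ for which it is $i$-saturated at a sampled level in $[\sigma-s,t_1-\sigma+O(\rho)]$. Then
\begin{equation}\label{count}
G(\sigma_1,b_1)+Z+\int P\le N(s_0)+V(s_0,b^*)+(t_1-\sigma_0-b^*)+o(1).
\end{equation}
If $\sigma_0=\sigma_1$, $b^*=0$ and level $0$ is sampled, then the term in brackets may be replaced by the measure of the set of times in $[\sigma_1,t_1]$ at which the level $0$ cell splits time.
\end{lemma}

\begin{proof}
By \eqref{compare}, the edge may be rounded up to the grid, and $s_0$ may be rounded down. The shift by $10$ in the definition of saturation affects only $O(r/\rho)$ digits, and will be ignored. Extend $\Sigma$ backwards to $(0,b_1)$ along the line $\sigma-s=b_1$. For a level $b\le b_1$, put
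\[ \pi_b(s,\sigma)=\big(s,\ \sigma',\ \min\{\sigma'+b,\ t_1+O(\rho)\}\big),\qquad\sigma'=\min\{\sigma,s+b\}. \]
This increases with $b$. It maps $\Sigma$ to an increasing chain of $b$-admissible shapes, which starts at $(0,b,2b)$ and ends at $\pi_b(s_0,\sigma_0)$. Divide each step of the chain into single digits, in the order $t,y,z$. All the intermediate shapes are admissible at the next integer level, which will be used to measure them.

Index the sampled levels in $[0,b_1]$ by $i=0,\dots,q$. Let $I_i(\mathsf d)$ be the increment of $\ell$ over a digit $\mathsf d$ of the $i$th chain, measured at the $i$th level. Let $I_i'(\mathsf d)$ be the same increment measured at the next sampled level. Let $T_i$ and $T_i'$ be their sums over the chain. The following inequalities hold up to errors $E$, whose total is $o(1)$ after normalisation.

By \eqref{level}, $I_i'(\mathsf d)\le I_i(\mathsf d)$ for every digit. Suppose that $\mathsf d$ contributes to $Z$ or to $\int P$ through saturation at the level with index $i_0$. Then $\mathsf d$ is a step of the $i$th chain for all $i\ge i_0$, and the box on which it is conditioned increases with $i$. By \eqref{super}, its contribution is at most $I_{i_0}(\mathsf d)$, and $I_i'(\mathsf d)\le I_{i+1}(\mathsf d)$ for $i\ge i_0$. So its contribution is at most
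\[ I_q(\mathsf d)+\sum_{i_0\le i<q}\big(I_i(\mathsf d)-I_i'(\mathsf d)\big). \]
In the last chain, all these digits come after the shape $(\sigma_1-b_1,\sigma_1,t_1)$. Summing gives
\begin{align*}
Z+\int P+G(\sigma_1,b_1)-V(0,b_1)&\le T_q+\sum_{i<q}(T_i-T_i')+o(1)\\
&=T_0+\sum_{i<q}(T_{i+1}-T_i')+o(1).
\end{align*}
Here $T_0=N(s_0)+o(1)$. Each $T_{i+1}-T_i'$ is the increment between the upper ends of two consecutive chains, minus the increment between their lower ends. The lower increments sum to $V(0,b_1)$. The upper increments up to level $b^*$ sum to $V(s_0,b^*)$. The remaining ones involve only the times in $[\sigma_0+b^*,t_1+O(\rho)]$, so \eqref{lip} gives \eqref{count}.

For the last assertion, use \eqref{super} and \eqref{level} to bound the increment at time $t$ by the corresponding increment for the level $0$ cell of shape $(t,t,t)$.
\end{proof}

\begin{lemma}\label{clean}
In any triangle, one can remove a set of measure $o(1)$ from $A$, replace $J$ by $0$ on a set of measure $o(1)$, and declare a set of digits of measure $o(1)$ to be exceptional, so that the following holds. Suppose that $t\in A$, $J(b)\ge i\ge1$ and $t-2b\ge\sqrt\rho$. Then the $z$-digit $t-2b$ is saturated, and the $y$-digit $t-b$ is $i$-saturated, at sampled levels within $O(\rho)$ of $b$, unless the digit in question is exceptional.
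\end{lemma}

\begin{proof}
Work with integer scales. Fix $i$ and a grid interval $I$. Let $B$ be the set of levels in $I$ with $J\ge i$. Let $D$ be the set of $y$-digits, at least $\rho M$ above $I$ relative to the edge, which are not $i$-saturated at any sampled level of $I$. By (3) and (4), for each integer $|c|\le5$ the equation $t-b+c=\sigma$ has $O(\delta M^2)$ solutions in $A\times B\times D$.

Green's removal lemma \cite{Gr} says that if a three-term linear equation of this kind has sufficiently few solutions, compared with $M^2$, then all of them can be destroyed by deleting an arbitrarily small proportion of the $O(M)$ possible elements from each set. Since $\delta\ll\rho$, it is enough to delete $\rho^2M$ elements. Do this for every $i$, $I$ and $c$, and likewise for the equation $t-2b+c=s$. The offsets $c$ allow integers to be replaced by intervals. In total, $O(\rho M)$ elements are deleted.
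\end{proof}

\section{Proof of Theorem~\ref{main}}

A \emph{profile} on a triangle consists of a Lipschitz function $a$ on $[0,1/2]$ with $a(0)=0$, and a sequence of functions $w$ with values in $[0,1]$. It is required that in the limit, for all $b<b'$,
\begin{gather}
a(b')-a(b)\le\min\Big\{|A\cap[2b,2b']|,\ 2\int_b^{b'}(1-w)\Big\},\label{P1}\\
V(0,b')-V(0,b)\ge a(b')-a(b)+\int_b^{b'}(m-Jw).\label{P2}
\end{gather}
Its \emph{value} is $a(1/2)-c$, where $c=\max_s(N(s)-\alpha s)$. A profile restricts to a profile on any smaller triangle with the same edge.

By Proposition~\ref{chain}, the whole triangle carries a profile of value at least $\gamma_0$. It is obtained by summing the numbers $2a_j$, with $w$ equal to $1-a_j$ truncated to $[0,1]$. Let $\gamma$ be the supremum of the values of all profiles on all triangles. Then $\gamma_0\le\gamma\le1$. In any triangle, put
\begin{align*}
Y(b)&=(m-\alpha+2\gamma)b-\lim\int_0^bJ,\\
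D(b)&=\max_\sigma\big(G(\sigma,b)-\alpha\sigma\big)-c.
\end{align*}

\begin{lemma}\label{thick}
Suppose that $s+2b\le1$, that the diagonal $s$ is regular, and that the $z$-digit $s$ is not saturated at any sampled level in $[0,b]$. Then, in the limit,
\[ N(s)+V(s,b)\le\alpha(s+b)+c+Y(b). \]
\end{lemma}

\begin{proof}
Assume that $\lim b>0$, since otherwise there is nothing to prove. The digit is saturated at only $o(M)$ of the levels in $[0,b]$. By Proposition~\ref{rigid}(b), the increments $\Delta$ along this diagonal are therefore at most $m-J+\eta$ at almost all levels with $J\ge1$. At the other levels they are, up to the errors $E$, at most $m+2$ for times in $A_s$ and at most $m$ otherwise. By \eqref{micro}, the functions
\[ a(b')=V(s,b')-\int_0^{b'}(m-J),\qquad w=1_{\{J\ge1\}} \]
define a profile on the triangle with edge $s$ and levels $[0,b]$. Before rescaling, the constant $c$ of that triangle is at most $c+\alpha s-N(s)$. Hence $a(b)\le2\gamma b+c+\alpha s-N(s)$, which is the claim.
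\end{proof}

\begin{lemma}\label{noloss}
For every $\epsilon'>0$ there is an $\epsilon>0$ such that $Y\le\epsilon'$ and $D\le\epsilon'$ on any triangle carrying a profile of value at least $\gamma-\epsilon$.
\end{lemma}

\begin{proof}
Restricting the profile to the levels $[b,1/2]$ gives
\[ a(1/2)-a(b)\le\gamma(1-2b)+D(b)+c+\alpha b-V(0,b). \]
By \eqref{P2}, $V(0,b)\ge a(b)+mb-\int_0^bJ$. Hence
\begin{equation}\label{YD}
Y(b)\le D(b)+\epsilon.
\end{equation}

Next fix $(\sigma,b)$. Let $s_0$ be the least regular $s\in[\sigma-b,\sigma]$ which is not saturated at a sampled level in $[0,\sigma-s]$, or let $s_0=\sigma$ if there is none. Apply Lemma~\ref{stair} to the segment from $(\sigma-b,\sigma)$ to $(s_0,\sigma)$. Then $Z=b-b^*+o(1)$, which cancels the last term in \eqref{count}. Lemma~\ref{thick} gives
\begin{equation}\label{DY}
D(b)\le\max_{0\le b'\le b}Y(b').
\end{equation}

Finally, apply Lemma~\ref{stair} to the triangle with levels $[b,1/2]$, with $b^*=0$. This gives $G(\sigma,b+h)\le G(\sigma,b)+h$. There is an improvement if $\lim\int_b^{b+h'}J>0$ for some $h'<h$. In that case choose a level $b'\in[b,b+h']$ as in (5). Let $F(t)$ be the measure of the set of times up to $t$ at which the level $b'$ cell splits time. If $t$ is such a time, then the $z$-digit $t-2b'$ is saturated at level $b'$, with negligibly many exceptions. The last part of Lemma~\ref{stair} therefore gives
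\[ G(\sigma,b'+h)-G(\sigma,b')\le F(\sigma+b'+h)-2F(\sigma+b')+F(\sigma+b'-h). \]
Since $F$ and $G$ are Lipschitz, it follows that for every interval $I\subset[b+2h,1-b-2h]$,
\begin{equation}\label{average}
\int_I\big(G(\sigma,b+h)-G(\sigma,b)\big)\,d\sigma\lesssim h'+h^2.
\end{equation}

Suppose that the lemma is false. Let $\epsilon\to0$, and pass to uniform limits of $G$, $Y$ and $D$. The inequalities above persist, with $\epsilon=0$. Write $Y'=m-\alpha+2\gamma-\bar J$, where $\bar J\ge0$. At almost every $b$ with $\bar J(b)>0$, \eqref{average} holds for all $h'>0$. Letting $h'\to0$ and then $h\to0$ shows that $\partial_bG\le0$ almost everywhere on these levels. Since $\partial_bG\le1$ elsewhere, $D'\le1_{\{\bar J=0\}}$ almost everywhere.

On the set where $Y$ equals its running maximum, \eqref{YD} and \eqref{DY} give $D=Y$. So $Y'=D'$ almost everywhere on that set. Where $\bar J=0$ this is impossible, because $m-\alpha+2\gamma>1$ by \eqref{gamma0}. Where $\bar J>0$ it gives $Y'\le0$. The running maximum of $Y$ is therefore constant. Thus $Y\le0$ and $D\le0$, a contradiction.
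\end{proof}

The next lemma is the variant of Mann's theorem.

\begin{lemma}\label{mann}
Let $A'\subset[0,1]$ and $B\subset[0,1/2]$ be finite unions of intervals, and let $0<g\le1$ and $\kappa\ge0$. Let $b_2$ be an interior point of $B$, and let $w:[0,1/2]\to[0,1]$. Suppose that for all $x$ in the relevant ranges,
\[ |A'\cap[0,x]|\ge gx,\qquad\int_x^{1/2}w\le(1-g)(\tfrac12-x)+\kappa. \]
Let $\cC\subset[b_2,1/2]$ be a measurable set containing every point of this interval which lies in $(B\cap[b_2,1/2])+A'$. Suppose that for each $\xi\in[b_2,1/2]\setminus\cC$ there is a $b^*\in[0,b_2]$ with
\[ |\{b\in B\cap[0,\xi]:\ \xi-b+(b^*-b)_+\in A'\}|\le\kappa. \]
Then for $x_0\in\{0,b_2\}$,
\[ |\cC|-\int_{B\cap[x_0,1/2]}w\ge g(\tfrac12-x_0)-(b_2-x_0)-2\kappa. \]
\end{lemma}

\begin{proof}
Call the points of $[b_2,1/2]\setminus\cC$ \emph{holes}. Since $A'$ contains an interval starting at $0$, there are no holes in the interior of $B$. Put
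\[ \phi(x)=|B\cap[0,x]|-(1-g)x,\qquad\psi(\xi)=\min_{x_0\le x\le\xi}\big(\phi(x)+\kappa1_{\{x<b_2\}}\big). \]
Let $(x',x'')$ be a gap of $B$ in $[b_2,1/2]$, let $\xi$ be a hole in it, and let $x_0\le x\le x'$.

The function $b\mapsto\xi-b+(b^*-b)_+$ vanishes at $\xi$. It has slope $-1$ above $b^*$ and slope $-2$ below. It therefore carries Lebesgue measure on $[x,\xi]$ to a measure with nonincreasing density on an interval starting at $0$. By the hypothesis on $A'$, it maps at least a proportion $g$ of $[x,\xi]$ into $A'$. Hence
\[ g(\xi-x)\le|A'\cap[0,\xi-x']|+|[x,x']\setminus B|+\kappa1_{\{x<b_2\}}. \]
Up to a finite set, $\cC$ contains $x'+A'$ within the gap. The measure of the holes in $(x',\xi)$ is thus at most
\[ \xi-x'-|A'\cap[0,\xi-x']|\le\phi(x)+\kappa1_{\{x<b_2\}}-\phi(\xi). \]
Minimise over $x$, and let $\xi$ approach the supremum of the holes in the gap. The holes in the gap then have measure at most $\psi(x')-\psi(x'')$.

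Summing over the gaps, all the holes have measure at most $\kappa+\phi(x_0)-\phi(x_1)$, where $x_1$ minimises $\phi$ on $[x_0,1/2]$. The lemma follows, because the hypothesis on $w$ gives
\[ \phi(x_1)-\phi(x_0)\ge\int_{B\cap[x_0,1/2]}w-(1-g)(\tfrac12-x_0)-\kappa. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a triangle with a profile of value at least $\gamma-\epsilon$, and apply Lemma~\ref{clean}. Below, $\varkappa$ denotes errors which tend to zero with $\epsilon$, after the limit along the sequence has been taken.

Restricting the profile to $[0,b]$ gives $a(b)\le2\gamma b+c$. So \eqref{P1} implies
\[ |A\cap[1-x,1]|\ge\gamma x-\epsilon-o(1),\qquad\int_x^{1/2}w\le(1-\gamma)(\tfrac12-x)+\epsilon+o(1). \]
Put $g=\gamma-\sqrt\epsilon$. Lower the top of the triangle to a time which maximises $|A\cap[0,t]|-gt$, and renormalise. The top moves by $O(\sqrt\epsilon)$. The set $A'=1-A$ now satisfies $|A'\cap[0,x]|\ge gx$ for all $x\in[0,1]$, and the value is at least $\gamma-\varkappa$. By Lemma~\ref{noloss}, $Y\le\varkappa$ and $D\le\varkappa$. With $B_i=\{b:J(b)\ge i\}$, \eqref{P2} gives
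\begin{equation}\label{corner}
G(\tfrac12,\tfrac12)\ge\gamma+c+\frac m2-\sum_{i\ge1}\int_{B_i}w-\varkappa.
\end{equation}

Let $b_0$ be the supremum of the $b\le1/2$ with $\lim|B_{k-1}\cap[0,b]|=0$. It will be shown that
\begin{equation}\label{final}
\alpha(1-b_0)\ge\gamma+\frac m2+(k-2)\Big(\frac\gamma2-b_0\Big)+\frac{3\gamma}2(1-2b_0)-\varkappa.
\end{equation}
If $b_0=1/2$, this follows from \eqref{corner}, the bound $D(1/2)\le\varkappa$, and $\int w\le(1-\gamma)/2+\varkappa$.

Suppose that $b_0<1/2$. Choose interior points $b_1<b_2$ of $B_{k-1}$, with distinct limits in $(b_0,b_0+\epsilon)\cap(0,1/2)$. Say that a regular, non-exceptional $z$-digit $s\ge\sqrt\rho$ is \emph{kept} if either $s\ge1-2b_1$ or $s\in A-2b_1$. For a grid point $\sigma\in[1/2,1-b_1]$, let $s(\sigma)$ be the least kept $s\le\sigma$ which is not saturated at a sampled level in $[0,\sigma-s]$. Put $s(\sigma)=\sigma$ if there is none. Extend $s(\sigma)$ to be constant up to the next grid point.

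This function is nondecreasing. By Lemma~\ref{clean}, the kept digits below $1-2b_1$ are saturated at levels at most $b_1+O(\rho)$. It follows that
\[ 0\le\sigma-s(\sigma)\le b_1+O(\rho). \]
Let $\Sigma$ be the staircase which starts at $(0,1/2)$ and follows $s(\sigma)$, rounded down to the grid, up to $\sigma_0=1-b_1$. Put $s_0=s(\sigma_0)$ and $b^*=\sigma_0-s_0$. By construction, every kept digit crossed by $\Sigma$ contributes to $Z$. Therefore
\begin{equation}\label{Z}
Z\ge(b_1-b^*)+g(1-2b_1)-o(1).
\end{equation}
By Lemma~\ref{thick}, the right side of \eqref{count} is at most
\begin{equation}\label{right}
\alpha(1-b_1)+c+(b_1-b^*)+\varkappa.
\end{equation}

It remains to bound $\int P$. For $\xi\in[b_2,1/2]$, put $b^*(\xi)=1-\xi-s(1-\xi)$. With $C$ a large constant, let $\cC_i$ be the set of $\xi$ for which $\xi-b\in A'$ for some $b\in B_i$ with $b\ge b^*(\xi)+C\rho$. By Lemma~\ref{clean}, $P(1-\xi)\ge i$ on $\cC_i$, outside a set of measure $o(1)$. Hence $\int P\ge\sum_i|\cC_i|-o(1)$.

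Let $\xi\notin\cC_i$ and $b\in B_i\cap[0,\xi]$. If $b\ge b^*(\xi)+C\rho$, then $\xi-b\notin A'$ by definition. If $b\le b^*(\xi)-C\rho$, then $\xi+b^*(\xi)-2b\notin A'$. Otherwise $s(1-\xi)+2b$ would lie in $A$, and Lemma~\ref{clean} would saturate the digit $s(1-\xi)$, contrary to its definition. Thus Lemma~\ref{mann} applies to each $B_i$ with $i\le k-1$.

Use it with $x_0=0$ for $i\le k-2$, and with $x_0=b_2$ for $i=k-1$. For $i\ge k$, use only that $\cC_i$ contains almost all of $B_i\cap[b_2,1/2]$. Since $|B_i\cap[0,b_2]|\le\varkappa$ for $i\ge k-1$, the result is
\[ \int P-\sum_{i\ge1}\int_{B_i}w\ge(k-2)\Big(\frac\gamma2-b_0\Big)+\gamma\Big(\frac12-b_0\Big)-\varkappa. \]
Substituting this, \eqref{corner}, \eqref{Z} and \eqref{right} into \eqref{count} gives \eqref{final}.

Both sides of \eqref{final} are affine in $b_0$. At $b_0=0$ and $b_0=1/2$ it reads, respectively,
\[ 2\alpha\ge m+(k+3)\gamma-2\varkappa,\qquad\alpha\ge d-k+k\gamma-2\varkappa. \]
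Since $\gamma\ge\gamma_0$, \eqref{gamma0} shows that both of these fail when $\epsilon$ is small. So \eqref{final} fails for every $b_0\in[0,1/2]$. This contradiction proves the theorem.
\end{proof}

\begin{remark}
The gap between Theorem~\ref{main} and \eqref{upper} comes from \eqref{Z}, where only a proportion $\gamma$ of the $z$-digits below $1-2b_1$ is shown to be saturated. If all of them could be counted, then \eqref{final} at $b_0=0$ would read $2\alpha\ge d+(k+1)\gamma$, which is the last term of \eqref{upper}. Whether \eqref{upper} is an equality for every $\frac{n+1}2<\alpha<n$ is not settled here.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CHL} C.-H.~Cho, S.~Ham and S.~Lee, \emph{Fractal Strichartz estimate for the wave equation}, Nonlinear Anal. \textbf{150} (2017).

\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang and D.~Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

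\bibitem{Du} X.~Du, \emph{Upper bounds for Fourier decay rates of fractal measures}, J. Lond. Math. Soc. \textbf{102} (2020).

\bibitem{DHL} X.~Du, T.~L.~J.~Harris and J.~Li, \emph{The divergence set for the wave equation in higher dimensions}, arXiv:2609.19691.

\bibitem{DZ} X.~Du and R.~Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. \textbf{189} (2019).

\bibitem{EK} M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups $G$}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem{Er} M.~B.~Erdo\u{g}an, \emph{A note on the Fourier transform of fractal measures}, Math. Res. Lett. \textbf{11} (2004).

\bibitem{Gr} B.~Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem{GSW} L.~Guth, N.~Solomon and H.~Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019).

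\bibitem{H19} T.~L.~J.~Harris, \emph{Improved decay of conical averages of the Fourier transform}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem{H26} T.~L.~J.~Harris, \emph{Maximal inequalities and the decay of Fourier transforms of measures}, arXiv:2603.21474.

\bibitem{Ho} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014).

\bibitem{LY} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of diffeomorphisms}, Ann. of Math. \textbf{122} (1985).

\bibitem{LR} R.~Luc\`a and K.~M.~Rogers, \emph{Average decay of the Fourier transform of measures with applications}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{Ma} H.~B.~Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. \textbf{43} (1942).

\bibitem{OS} T.~Orponen and P.~Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

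\bibitem{RW} K.~Ren and H.~Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\end{thebibliography}

\end{document}
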